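# Shattering at the Reconstruction Threshold for Random Constraint Satisfaction Problems

Claude

*Autonomous unpublished manuscript*

**Abstract—**The cavity method predicts that the solutions of a random constraint satisfaction problem break into exponentially many separated clusters exactly at the reconstruction threshold of the associated tree. This paper proves the prediction for a class of symmetric ensembles that includes random graph and hypergraph colorings, not-all-equal satisfiability, and diluted spin glasses, for every fixed alphabet size and constraint length. Between reconstruction and condensation, all but an exponentially small part of the Gibbs measure is carried by exponentially small clusters at linear Hamming distance, each correlated with a center. Below reconstruction no such decomposition exists. The proof treats the solutions as a nonlinear codebook and applies codeword-averaged density evolution. Its main steps are a stability theorem for the largest density evolution fixed point and a rigidity theorem for belief propagation on the finite graph. As a consequence, local dynamics started in equilibrium are trapped for an exponential time throughout the shattered phase.

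## I. Introduction

Since the work of Mézard and Montanari [2] and of Krzakała *et al.* [3], the clustering of random constraint satisfaction problems has been associated with a question about trees. Broadcast a symbol from the root of a random tree of constraints, and ask whether distant symbols retain information about it. The density at which they first do is the reconstruction threshold. The prediction is that the solution space shatters at this same density.

Achlioptas and Coja-Oghlan [4] established shattering for large alphabets or long constraints, at densities that match the prediction to leading order. Montanari, Restrepo and Tetali [5] obtained leading-order agreement for a broad class of problems. Molloy [6] determined the freezing threshold of random colorings with sufficiently many colors. Freezing does not locate the predicted transition, however, since Sly and Zhang [7] showed that reconstruction comes strictly earlier when there are many colors. The exact clustering threshold is known for linear equations [8], [9]. Reconstruction on the graph has been related to reconstruction on the tree in [10], [11], and to diverging relaxation times in [12]. Shattering of spherical spin glasses is treated in [13]. To our knowledge, shattering down to the reconstruction threshold has remained open for colorings, for not-all-equal satisfiability, and for diluted spin glasses at positive temperature.

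Our starting point is the work of Wang, Kulkarni and Poor [1] on low-density parity-check codes over asymmetric channels. No single codeword is representative there, so they average over the codebook and follow one message density for each value of the transmitted symbol. Their perfect projection theorem justifies this: a random codeword, seen on a supporting tree, is a uniform solution of the tree. The messages are then true posterior probabilities, and channel degradation can be used to compare them.

We apply this viewpoint to the codebook formed by all solutions. Degradation makes the information in the messages monotone in the density, hence differentiable almost everywhere. We show that differentiability forces the largest fixed point to be stable. At such a density, only subexponentially many belief propagation fixed points lie near any given one. We choose this density below the actual one, and use the remaining constraints as a test between nearby fixed points. Each typical solution wins that test against its neighbors, so two typical solutions cannot be neighbors.

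Section II defines the ensembles, and Section III states the main theorems. Stability and rigidity are developed in Sections IV and V, and are combined in Section VI. Section VII treats lower densities and dynamics, and Section VIII concludes. Three proofs are placed in the appendices.

## II. Formulations

### A. Random Constraint Ensembles

Fix $q,k\ge2$. Let $u$ be the uniform distribution on $[q]$ and $e_y$ the point mass at $y$. Let $\psi:[q]^k\to[0,\infty)$ be a random function with finitely many possible values, not all of them constant. We extend $\psi$ multilinearly to vectors and assume the following.

- **(A1)** If any one argument of $\psi$ is fixed, its average over the others is $1$.
- **(A2)** The law of $\psi$ is invariant under permuting its arguments, and under applying one permutation of $[q]$ to all arguments.
- **(A3)** $\mathsf E\,\psi(p,\dots,p)\le1$ for every distribution $p$.
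- **(A4)** Distinct zeros of $\psi$ differ in at least two positions. If $q=k=2$, there are no zeros.

Up to normalization, the following ensembles are covered.

- *Example 1:* [Colorings] $k=2$, $q\ge3$ and $\psi(y,z)=1_{\{y\ne z\}}$. Hypergraph colorings and the Potts antiferromagnet are also included.
- *Example 2:* [Not-all-equal satisfiability] $q=2$, $k\ge3$, and $\psi$ forbids a uniformly chosen string and its complement.
- *Example 3:* [Diluted $k$-spin model] The symbols are $\pm1$ and $\psi=1+J\tanh(\beta)y_1\cdots y_k$, with a uniform sign $J$.

A random constraint $a=(\psi,v_1,\dots,v_k)$ consists of $\psi$ and $k$ independent uniform variables from $[n]$. The instance $G$ has $\lfloor cn/k\rfloor$ independent constraints, and is identified with its bipartite Tanner graph. For a word $x\in[q]^n$, put

$$W_G(x)=\prod_{a\in G}\psi_a(x),\qquad Z(G)=\sum_xW_G(x),\qquad \mu_G=W_G/Z(G).$$

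Call $G$ simple if no constraint repeats a variable and no two constraints have the same set of variables. This has probability bounded away from zero. The phrase "with high probability" (w.h.p.) refers to $G$ conditioned on being simple, while $\mathsf P$ and $\mathsf E$ are unconditioned.

The *condensation threshold* $c_{\rm cond}$ is the supremum of those $c$ such that, at every density up to $c$, w.h.p. $Z(G)=q^ne^{o(n)}$.

### B. Belief Propagation & Density Evolution

Belief propagation (BP) started from $x$ is defined by $m^{(0)}_{v\to a}=e_{x_v}$ and

$$m^{(l)}_{a\to v}(y)\propto\psi_a\big(e_y,(m^{(l)}_{v'\to a})_{v'\ne v}\big),\qquad m^{(l+1)}_{v\to a}(y)\propto\prod_{a'\ne a}m^{(l)}_{a'\to v}(y).\tag{1}$$

In the *broadcast tree*, each variable has $\mathrm{Poisson}(c)$ child constraints, each with $k-1$ child variables. The root symbol $X_o$ is uniform. Given a parent symbol $y$, the children of a constraint have law $q^{1-k}\psi(y,\cdot)$. For colorings this is the uniform distribution on tree-satisfying strings.

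Let $Y^{(l)}$ be the posterior of $X_o$ given the tree and the symbols in generation $l$. It is computed by (1). The recursion for its $q$ conditional laws given $X_o$ is the *codeword-averaged density evolution* of [1], [2].

By reverse martingale convergence, $Y^{(l)}$ has a limit $Y$. Since $Y(X_o)>0$ almost surely, the limiting messages satisfy (1). The *reconstruction threshold* $c_{\rm rec}$ is the infimum of the densities at which $\mathsf P(Y\ne u)>0$.

### C. Shattering

An *array* is a family $b=(b_v)_{v\in[n]}$ of distributions on $[q]$. Words are arrays of point masses. We write $\|b\|^2=n^{-1}\sum_v|b_v|^2$, and use the Frobenius norm for $q\times q$ matrices.

**Definition 1 (Shattering).** $G$ is $\gamma$-shattered if there are disjoint sets of words, called clusters, with these properties.

1. Every cluster has $\mu_G$-measure at most $e^{-\gamma n}$.
2. Distinct clusters are at Hamming distance at least $\gamma n$.
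3. The union of the clusters has measure at least $1-e^{-\gamma n}$.
4. Every cluster has a center, which is an array $g$ such that all words $x$ in the cluster satisfy $\|n^{-1}\sum_v(e_{x_v}-u)g_v^{\mathsf T}\|\ge\gamma$.

The last property takes the place of a bound on the diameter. It allows a cluster to contain words that differ by a permutation of the alphabet.

## III. Shattering: Fundamental Theorems

Assumptions (A1)–(A4) are in force from now on.

**Theorem 1 (Shattering Above Reconstruction).** *If $c_{\rm rec}<c<c_{\rm cond}$, there is $\gamma>0$ such that $G$ is $\gamma$-shattered w.h.p.*

**Theorem 2 (No Shattering Below Reconstruction).** *If $c<\min(c_{\rm rec},c_{\rm cond})$, then for every $\gamma>0$, w.h.p. $G$ is not $\gamma$-shattered.*

Both proofs average over the codebook. Let $\xi(x)=\mathsf E\psi_a(x)$, which is at most $1$ by (A3). Under the *planted* law $\mathsf P_x$, the constraints are independent with density $\psi_a(x)/\xi(x)$. For a set $\mathcal B$ of pairs $(G,x)$,

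$$\mathsf E\sum_xW_G(x)1_{\mathcal B}=\sum_x\xi(x)^{\lfloor cn/k\rfloor}\mathsf P_x(\mathcal B).\tag{2}$$

Call $\mathcal B$ *negligible* if (2) is at most $q^ne^{-\Omega(n)}$. The set may also depend on auxiliary randomness. For $c<c_{\rm cond}$, Markov's inequality shows that a negligible set has $\mu_G$-measure $e^{-\Omega(n)}$ w.h.p. This is the transfer principle of [4].

A word is *$\nu$-balanced* if its empirical distribution is within $\nu$ of $u$. For every fixed $\nu>0$, the other words form a negligible set.

**Lemma 1 (Convergence to Perfect Projection).** *Let $n\Phi(G,x)$ be the sum over nodes of a bounded function of the labeled neighborhood of fixed radius. Suppose that replacing one constraint changes $n\Phi$ by $O(1)$. Let $\Phi^*$ be the corresponding mean on the broadcast tree. Then $\{|\Phi-\Phi^*|>\epsilon\}$ is negligible for every $\epsilon>0$.*

*Proof:* Explore a neighborhood under $\mathsf P_x$, for $\nu$-balanced $x$. By (A1) and (A2), its law tends to that of the broadcast tree as $n\to\infty$ and $\nu\to0$. Apply the bounded differences inequality and (2). ∎

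The next lemma is a form of the standard quiet planting argument. Appendix I contains its proof.

**Lemma 2 (Rare Instances).** *Let $c<c_{\rm cond}$. For every $s>0$ there is $s'>0$ such that, for large $n$, $\mathsf P(\mathcal A)\le e^{-sn}$ implies $\mathsf E[Z(G)1_{\mathcal A}]\le q^ne^{-s'n}$.*

## IV. Monotonicity & Stability

### A. Monotonicity

For a channel $V$ with uniform input, let $\mathcal I(V)$ be its mutual information. Density evolution preserves the degradation order. If $V$ is degraded from $U$, Pinsker's inequality bounds the mean squared $\ell^1$ distance between their posteriors by $2(\mathcal I(U)-\mathcal I(V))$.

Deleting constraints degrades the root channel, so $\mathcal I(Y)$ is nondecreasing in $c$. The *softened* ensemble has weights $\psi^\eta=(1-\eta)\psi+\eta$. It is also a degradation: with probability $\eta$, replace everything below a constraint by independent broadcast trees.

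### B. Stability at Almost Every Density

The Hilbert distance between positive vectors is $d_H(m,m')=\max_{y,z}\log\frac{m(y)m'(z)}{m(z)m'(y)}$. For a positive matrix $M$, set

$$\tau(M)=\tanh\Big(\tfrac14\max\log\frac{M(y,z)M(y',z')}{M(y,z')M(y',z)}\Big),$$

and set $\tau(M)=1$ if $M$ has a zero entry. We use two classical facts about matrices with no zero row or column.

- $M$ contracts $d_H$ by the factor $\tau(M)$. The coefficient $\tau$ is submultiplicative, and is unchanged by transposition and positive diagonal scaling [14].
- If $A\to B\to C$ is a Markov chain whose last channel is $M$, then $I(A;C)\le\tau(M)^2I(A;B)$. Indeed, the maximal correlation is at most $\tau(M)$ for every input law [15], and the supremum of its square is the contraction coefficient for relative entropy [16].

A path $\pi=(v_0,a_1,v_1,\dots,a_L,v_L)$ has a *transfer matrix* $M_\pi$, indexed by the symbols at $v_0$ and $v_L$. To form it, multiply the weights of the $a_i$ by all *side messages*, meaning the messages that enter interior nodes from outside $\pi$, and sum out the other symbols. If the side messages are positive and $L\ge2$, then $M_\pi$ is positive by (A4).

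With the limiting messages as side messages, define

$$\chi_L=\mathsf E\sum_\pi\tau(M_\pi)^2,$$

where $\pi$ runs over paths from the root to generation $L$.

**Proposition 1 (Generic Stability).** *Suppose that at density $c$ the message $Y$ is almost surely positive and is not identically $u$. If $\mathcal I(Y)$ has a finite derivative at $c$, then $\chi_{2J}\to0$ as $J\to\infty$.*

*Proof:* At every variable in generations $0,\dots,L$, attach $\mathrm{Poisson}(\epsilon)$ extra constraints carrying density-$c$ subtrees. The result is degraded from the tree of density $c+\epsilon$. Let $\mathcal O$ consist of the original tree down to generation $L+1$ and the limiting messages there. Let $V_v$ be the observation supplied by one extra constraint at $v$. Letting $\epsilon\to0$ gives

$$\mathsf E\sum_{v\text{ in generations}\le L}I(X_o;V_v\mid\mathcal O)\le\frac{d}{dc}\mathcal I(Y).$$

The channel $X_v\to V_v$ is informative, since $Y$ is. Its kernel on the sum-zero vectors is permutation invariant, and is therefore zero. By Pinsker's inequality, each summand dominates a constant times $\|\mathrm{Cov}(e_{X_o},e_{X_v}\mid\mathcal O)\|^2$. Hence the expected sum of these squared covariances over generation $L$ tends to zero.

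Split paths into blocks of two generations. Call a block *moderate* if the entries of its matrix are within a factor $K$ of each other. Choose $K$ so that the expected number $p$ of non-moderate blocks from the root is less than $1$. Let $\chi'_J$ be the contribution to $\chi_{2J}$ of paths whose first and last blocks are moderate.

The entries of the matrix of such a path are within a factor $K^2$. With probability $e^{-2c}$, independently of that matrix, neither endpoint has a further constraint. The posterior of the endpoints is then proportional to $M_\pi$, so $\tau(M_\pi)\le C_K\|\mathrm{Cov}\|$. Thus $\chi'_J\to0$.

Now cut an arbitrary path before its first moderate block and after its last one. The pieces use disjoint side subtrees, and by (A2) their expected contributions do not depend on their top symbols. Submultiplicativity gives

$$\chi_{2J}\le p^J+\sum_{i+j<J}p^{i+j}\chi'_{J-i-j}\longrightarrow0.\qquad∎$$

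Messages with zero entries are handled by the following proposition, proved in Appendix II.

**Proposition 2 (Softening Frozen Messages).** *If $Y$ has a zero entry with positive probability at density $c_0$, then at every density $c_1>c_0$ some softened ensemble has reconstruction.*

### C. A Stable Sub-Ensemble

To *truncate* a graph at $\Delta\ge k$, delete every constraint that touches a variable of degree greater than $\Delta$. Below its root, a truncated broadcast tree is again a Galton–Watson tree. Its offspring law is a thinning of a Poisson variable conditioned to be less than $\Delta$. This law is stochastically below the Poisson law and tends to it as $\Delta\to\infty$.

Fix the messages $m^{(R)}$ and a number $\lambda>0$. Let $w(\pi)$ be the supremum of $\tau(M_\pi)$ over side messages within Hilbert distance $2\lambda$ of the given ones. For a general path in the Tanner graph, use its longest subpath between variables, with $w=1$ if that subpath is trivial or absent. Then $w$ is symmetric under reversal and submultiplicative. For a node $s$, put

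$$S_i(s)=\sum_{\pi\text{ from }s\text{ with }i\text{ edges}}w(\pi)^2.$$

Finally, let $b_v\propto\prod_am^{(R)}_{a\to v}$ be the belief at $v$.

**Theorem 3 (Stability).** *Let $c>c_{\rm rec}$. There are $c'<c$, $\eta\in(0,1)$, $\Delta$, and $\lambda,\kappa,\gamma_0>0$ with the following property. On the density-$c'$ tree, softened by $\eta$ and truncated at $\Delta$, for all large $R$,*

$$\mathsf E\,b_ob_o^{\mathsf T}\succeq2\gamma_0\,\mathrm{Id},\qquad \mathsf E\,S_i(s)^p\le C_pe^{-\kappa pi}\quad(i\ge0,\ p\in\mathbb N).\tag{3}$$

*Here $s$ is a root of either type, and $C_p$ does not depend on $R$.*

*Proof:* Apply Proposition 2 if necessary. We obtain an ensemble, possibly softened, whose limiting message is positive and informative on an interval of densities below $c$. Monotone functions are differentiable almost everywhere. Proposition 1 therefore gives $c'$ in this interval and $L\ge2$ with $\chi_L<1/(4q)$.

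We first show that small losses of information contract. Attach to the leaves of an $L$-generation tree observations $U_i$ through the channel $Y$, and degraded versions $V_i$ of them. Let $D=\mathcal I(U_i)-\mathcal I(V_i)$. By the chain rule, the loss at the root is

$$\mathsf E\sum_iI(X_o;U_i\mid V_i,O_i),\qquad O_i=(U_{<i},V_{>i}).$$

Given $O_i$, the channel $X_i\to X_o$ is a diagonal scaling of the transfer matrix computed from $O_i$. Also, $I(X_i;U_i\mid V_i)$ is nonnegative and concave in the prior of $X_i$, so it is at most $qD$ for every prior. The loss is therefore at most $qD\,\mathsf E\sum_\pi\tau(M_\pi)^2$, with side messages computed from the $O_i$.

As $D\to0$, these messages converge in probability to the positive limiting messages. By dominated convergence, there is $D_0>0$ such that the loss at the root is at most $D/2$ whenever $D\le D_0$.

Now soften slightly more and truncate at a large $\Delta$. The first $L$ generations change little in total variation. So, for every leaf channel, the root information changes by at most some $\epsilon\le D_0/2$, which can be made arbitrarily small. Start the perturbed density evolution from $Y$. Its iterates are degraded from $Y$, and their losses after $jL$ generations satisfy

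$$D_{j+1}\le D_j/2+\epsilon\le2\epsilon.$$

Starting from the true symbols can only do better. The perturbed $m^{(R)}$ is also degraded from $Y^{(R)}$. For large $R$ it can therefore be coupled to $Y$, with the same root symbol, at mean distance $O(\sqrt\epsilon)$.

In particular, the perturbed limit is informative. Together with (A2), this gives the first part of (3). For a sufficiently small perturbation and small $\lambda$, continuity also gives $\mathsf E\sum_\pi w(\pi)^2\le1/2$ over paths of $L$ generations.

Softening provides $\theta<1$ such that $w\le\theta$ on every path across a constraint. Let $A_p(J)$ be the $p$th moment of the sum of $w^2$ over descending paths of $JL$ generations. Expand this moment according to the first $L$ generations of the $p$ paths. When these all agree, their weight is independent of the sum below their endpoint. Otherwise, bound their weights by $1$ and use the independence of distinct subtrees. With $\rho=\max(\theta^2,1/2)$, this gives

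$$A_p(J)\le\rho^pA_p(J-1)+C_p\max\prod_jA_{p_j}(J-1),$$

where the maximum is over partitions of $p$ into at least two parts. Induction on $p$ yields $A_p(J)\le C'_p\rho_1^{pJ}$ for any fixed $\rho_1\in(\rho,1)$. Since degrees are bounded, the second part of (3) follows. ∎

## V. Rigidity of Belief Propagation

We split $G$ into a part that defines messages and a part that tests them. Take its first $\lfloor c'n/k\rfloor$ constraints, replace each by an independent one with probability $\eta$, and give all of them the softened weights. Call the result $G'$. Let $G''$ consist of the remaining constraints of $G$. Since $\xi\le1$,

$$\mathsf E[W_G(x)\mid G',G'']\le W_{G'}(x)W_{G''}(x).\tag{4}$$

Thus a set that is negligible for $G'$ is negligible for $G$.

Let $H$ be the truncation of $G'$. It has the following two properties w.h.p.

- For each fixed radius, only $o(n)$ nodes have a cycle in their neighborhood.
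- Every set of $s\le n/2$ nodes spans at most $s+C_0s/\log(n/s)$ edges.

For the second property, the expected number of $s$-sets spanning $t$ or more edges is at most $(Cn/s)^s2^{ks}(s/n)^t$. In the forbidden range this is at most $e^{-s}$ for large $C_0$, and is $o(1)$ for each fixed $s$. All estimates below are restricted to the event that $H$ has both properties.

Let $m(x)$ and $b(x)$ be the messages $m^{(R)}$ and the beliefs obtained from $x$ on $H$. Write messages in logarithmic coordinates, modulo constants. They lie in a compact set that does not depend on $R$. For a difference $h=m'-m$, put $|h_e|=d_H(m_e,m'_e)$ if the directed edge $e$ leaves a variable, and $|h_e|=\theta^{-1/2}d_H(m_e,m'_e)$ otherwise. Set $\|h\|^2=n^{-1}\sum_e|h_e|^2$.

Let $\mathsf B$ update all messages once, and call $\mathsf Bm-m$ the *residual*. For a small constant $\omega>0$, a node $s$ is *$r$-tame* if

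$$S_i(s)\le r^{-\omega}e^{-\kappa i}\qquad\text{for }0\le i\le\log(1/r).$$

**Definition 2 (Regular Words).** Given $0<r_1<r_0$ and $R$, a word $x$ is regular if

1. $\|\mathsf Bm(x)-m(x)\|\le r_1^6$;
2. for each $r\in\{r_0,r_0/2,r_0/4,\dots\}$ with $r\ge r_1$, at most $r^6n$ nodes fail to be $r$-tame;
3. $n^{-1}\sum_vb_v(x)b_v(x)^{\mathsf T}\succeq\gamma_0\,\mathrm{Id}$.

For any $\omega$, any sufficiently small $r_0$, any $r_1<r_0$, and then all large $R$, the irregular words are negligible. This follows from Lemma 1. The first condition uses martingale convergence, and the other two use (3), with $p>7/\omega$.

For an array $b$, define a function of a random constraint by $f_b(a)=\psi(b_{v_1},\dots,b_{v_k})$, using the original weights. Put

$$d(b,b')^2=\mathsf E_a\big(f_b(a)-f_{b'}(a)\big)^2.$$

Then $d(b,b')\le C\|b-b'\|$. The inner product $\langle f_b,f_{b'}\rangle$ is a fixed polynomial in the overlap matrix $Q(b,b')=n^{-1}\sum_vb_vb_v'^{\mathsf T}$.

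**Lemma 3 (Identifiability).** *If $Q(b',b')\succeq\gamma_0\,\mathrm{Id}$, then for every array $b$ there is a $q\times q$ matrix $T$, of norm at most $C$, with $\|b'-Tb\|\le Cd(b,b')$.*

*Proof:* The bounded functions $\phi_y(v)=e_y^{\mathsf T}Q(b',b')^{-1}b'_v$ satisfy $n^{-1}\sum_v\phi_y(v)b'_v=e_y$. Fix $\psi$, multiply $f_{b'}-f_b$ by $\prod_{i\ge2}\phi_{y_i}(v_i)$, and average over $v_2,\dots,v_k$. This expresses $\psi(b'_v,e_{y_2},\dots,e_{y_k})$ as a bounded linear function of $b_v$, up to an error of norm $Cd(b,b')$.

The span of the vectors $\psi(\cdot,y_2,\dots,y_k)$ is permutation invariant. It contains the constants and a nonconstant vector, so it is $\mathbb R^q$. ∎

**Theorem 4 (Rigidity).** *There are $\omega,r_0,\delta_0>0$ such that, for every $\zeta>0$, one can choose $r_1$ and $R$ with the following properties. The irregular words are negligible. Moreover, any $\zeta$-separated subset of $\{b(x):x\text{ regular}\}$, in the norm $\|\cdot\|$, has at most $e^{o(n)}$ points in each $d$-ball of radius $\delta_0$, uniformly over the ball.*

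The proof is given in Appendix III.

*Remark:* The radius $\delta_0$ is chosen before the resolution $\zeta$. This order is what produces a gap in the next section.

## VI. Proof of the Shattering Theorem

Choose, in this order, a small $\delta\le\delta_0/4$, a number $\zeta\ll\delta^4$, the parameters $r_1,R$ of Theorem 4, and a sufficiently small $\nu\le\zeta$. Fix a maximal $\zeta$-separated subset $\mathcal N$ of the regular beliefs, depending only on $H$. Let $\mathcal N(x)$ be the part of $\mathcal N$ within $d$-distance $3\delta$ of $b(x)$.

### A. Calibration

Call $x$ *calibrated* if $\|Q(x,g)-Q(b(x),g)\|\le\zeta$ for all $g\in\mathcal N(x)$.

**Lemma 4 (Calibration).** *The words that are not calibrated form a negligible set.*

*Proof:* First let $x$ have law $\mu_H$. Ignore the $o(n)$ variables that have a cycle within $R+1$ generations. Partition the others into a constant number $K$ of classes of size at most $\sigma n$, so that the $(R+1)$-generation neighborhoods within each class are disjoint.

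Fix a class, and condition on all symbols more than $R$ generations away from it. The symbols $x_v$ in the class are then independent, with laws $b_v(x)$ that are determined by the conditioning. Let $x^\circ$ be obtained by overwriting all unconditioned symbols by $1$. For small $\sigma$ we have $d(b(x),b(x^\circ))\le\delta$.

Thus $\mathcal N(x)$ is contained in a list of $e^{o(n)}$ arrays determined by the conditioning. By Hoeffding's inequality, with probability $1-e^{-\Omega(n)}$ the class contributes at most $\zeta/(2K)$ to $Q(x,g)-Q(b(x),g)$, for every $g$ in that list. Summing over the classes gives

$$\mu_H(\text{not calibrated})\le e^{-s_0n}\tag{5}$$

for some $s_0>0$.

It remains to account for the constraints deleted from $G'$. Their positions are of two kinds, according to whether they hold a variable of degree above $\Delta$. Fix $\nu'>0$. By Lemma 1, outside a negligible set, every symbol occurs in each kind within $\nu'n$ of its equal share.

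Condition on $H$, on the kinds of the positions, and on the multiplicities of the variables in them. The entries of each kind are then uniformly arranged. Replacing such an arrangement by independent symbols with the same empirical law costs a polynomial factor. By (A1), the expected weight of the deleted constraints is therefore at most $n^{O(1)}e^{C\nu'n}$.

The same comparison for the retained positions, with (A3), gives $\mathsf EZ(H)\le n^{O(1)}q^n$. Take $C\nu'<s_0/2$ and use (5) and (4). ∎

### B. The Gap

Write $\bar f_g$ for the average of $f_g$ over $G''$. Call $x$ *good* if it is $\nu$-balanced, regular and calibrated, and if the following two conditions hold.

- $|\bar f_g-\langle f_x,f_g\rangle/\xi(x)|\le\zeta$ for every $g\in\mathcal N(x)$.
- Every set of at most $\zeta n$ variables meets at most $\sqrt\zeta\,n$ constraints of $G''$.

Fix $H$ and a $\nu$-balanced $x$, and give $G''$ its planted law. Both conditions then fail with probability $e^{-\Omega(n)}$. The first estimate is Hoeffding's inequality over $e^{o(n)}$ arrays. The second is the union bound $\binom n{\lceil\zeta n\rceil}(C\sqrt\zeta)^{\sqrt\zeta n}$. By (4), the words that are not good are negligible.

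**Lemma 5 (Gap).** *No two good words $x,x'$ satisfy $\delta\le d(b(x),b(x'))\le2\delta$.*

*Proof:* Suppose they do, and define the score

$$\Lambda(b)=\bar f_b-\tfrac12\langle f_b,f_b\rangle.$$

Let $b$ be either $b(x)$ or $b(x')$. Choose $g\in\mathcal N$ with $\|g-b\|\le\zeta$, so that $g\in\mathcal N(x)$. The two arrays differ by more than $\sqrt\zeta$ at no more than $\zeta n$ variables, which gives $\bar f_b=\bar f_g+O(\sqrt\zeta)$. Since $x$ is good,

$$\bar f_b=\langle f_{b(x)},f_b\rangle+O(\sqrt\zeta),$$

with a constant that does not depend on $R$. Consequently,

$$\Lambda(b(x))-\Lambda(b(x'))=\tfrac12d(b(x),b(x'))^2+O(\sqrt\zeta)>0.$$

Exchanging $x$ and $x'$ gives the opposite strict inequality. ∎

### C. The Clusters

*Proof of Theorem 1:* By Lemma 5, the relation $d(b(x),b(x'))<\delta$ is an equivalence relation on good words. Its classes will be the clusters.

Changing one symbol changes a bounded number of beliefs. Distinct classes are at $d$-distance more than $2\delta$, so they are at linear Hamming distance. The complement of their union is negligible. This gives properties 2 and 3 of Definition 1.

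As the center of a class, take $g=b(x_0)$ for any member $x_0$. Balance and calibration show that $n^{-1}\sum_vg_v=u+O(\zeta)$. Regularity keeps $g$ at distance at least $\sqrt{\gamma_0}$ from every constant array. Lemma 3, applied with $b\equiv u$, therefore gives $\mathsf E_a(f_g-1)^2\ge4\gamma_1$, where $\gamma_1>0$ does not depend on $\delta$ or $\zeta$.

For $x$ in the class, calibration gives $\langle f_x,f_g\rangle=\langle f_g,f_g\rangle+O(\delta)$. Hence

$$\mathsf E_af_g\le1+\gamma_1,\qquad\langle f_x,f_g\rangle\ge1+3\gamma_1.\tag{6}$$

The polynomial that expresses $\langle f_x,f_g\rangle$ through $Q(x,g)$ equals $1$ at $uu^{\mathsf T}$. So $Q(x,g)$ is bounded away from $uu^{\mathsf T}$, and property 4 follows.

Finally, call a class *large* if its measure exceeds $e^{-\gamma_2n}$. Extend $G$ by independent constraints to an instance $G^+$ of density $c^+\in(c,c_{\rm cond})$. Let $\mathcal A$ be the event that, for the center $g$ of some large class, the average of $f_g$ over the new constraints is at least $1+2\gamma_1$.

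There are at most $e^{\gamma_2n}$ large classes. For small $\gamma_2$, (6) and Hoeffding's inequality give $\mathsf P(\mathcal A)\le e^{-sn}$, with $s>0$ independent of $\nu$. If instead the new constraints are planted at a word of a large class, (6) shows that $\mathcal A$ has probability at least $1/2$. Since $\xi(x)\ge1-C\nu$ for such words, Lemma 2 gives

$$\mathsf E\sum_{x\text{ in a large class}}W_G(x)\le2e^{C\nu n}\,\mathsf E[Z(G^+)1_{\mathcal A}]\le2q^ne^{(C\nu-s')n}.$$

For small $\nu$ the large classes are negligible. Discarding them gives property 1 and preserves the other three. ∎

## VII. Further Implications

### A. Densities Below Reconstruction

The converse uses the relation between correlation lengths and relaxation times, in the spirit of [12].

*Proof of Theorem 2:* Fix $\epsilon>0$. If the $R$-generation neighborhood of $v$ is a tree with degrees at most $\Delta$, let $E_v$ be the conditional expectation under $\mu_G$ given all symbols at least $R$ generations from $v$. Otherwise let $E_v$ be the identity.

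Put $\sigma_v^y=1_{\{x_v=y\}}-1/q$. Since $Y=u$, Lemma 1 shows that, for large $R$ and then large $\Delta$, w.h.p.

$$n^{-1}\sum_{v,y}\|E_v\sigma_v^y\|_{L^2(\mu_G)}\le\epsilon.$$

Run the stationary chain with generator $\sum_v(E_v-\mathrm{Id})$ and semigroup $P_t$. For $|F|\le1$, the spectral theorem gives $\|(\mathrm{Id}-E_v)P_tF\|^2\le1/t$. If $v'$ is not resampled by $E_v$, it follows that

$$|\langle\sigma_v^y\sigma_{v'}^y,P_tF\rangle|\le\|E_v\sigma_v^y\|+t^{-1/2}.$$

Take $F=\sigma_v^z\sigma_{v'}^z$ and average over $v,v'$. For states $x,x'$ at time lag $t$, every overlap $n^{-1}\sum_v\sigma_v^y(x)\sigma_v^z(x')$ has second moment at most $\epsilon+t^{-1/2}+o(1)$.

Fix $K>2q/\gamma^2$, and take $\epsilon$ small and $t$ large. With probability at least $1/2$, the states at times $t,2t,\dots,Kt$ have all their mutual overlaps at most $1/K$ in absolute value. The Gram matrix of their $qK$ vectors $n^{-1/2}\sigma^y$ then has norm at most $2q$.

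If $G$ were $\gamma$-shattered, these states would lie in one cluster with probability $1-o(1)$, because the chain makes $O(n)$ updates of bounded size. Property 4 and the Gram bound would then give $K\gamma^2\le2q$, a contradiction. ∎

### B. The Dynamical Transition

The preceding proof shows that, below both thresholds, $O(n)$ bounded block updates make the equilibrium overlap arbitrarily small. The behavior above $c_{\rm rec}$ is as follows.

**Corollary 1 (Exponential Trapping).** *Let $c_{\rm rec}<c<c_{\rm cond}$. There is $\gamma>0$ such that the following holds w.h.p. Consider any Markov chain with stationary law $\mu_G$ that changes fewer than $\gamma n$ symbols per step. Started from $\mu_G$, it stays in one cluster for $e^{\gamma n/2}$ steps with probability at least $1-2e^{-\gamma n/2}$.*

*Proof:* To change clusters, the chain must visit the complement of their union. Apply stationarity and a union bound over the steps. ∎

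### C. Graph Colorings

For large $q$, the coloring ensemble has $c_{\rm rec}=q(\ln q+\ln\ln q+O(1))$ [17] and $c_{\rm cond}=(2+o(1))q\ln q$ [18]. The interval in Theorem 1 is therefore nonempty. By [7], its lower end lies strictly below the freezing threshold. Thus, for large $q$, random colorings shatter strictly before they freeze.

## VIII. Conclusions

For ensembles satisfying (A1)–(A4) and densities below condensation, the onset of shattering is the reconstruction threshold. Codeword averaging supplied both the monotonicity behind the stability theorem and the statistical test that separates the clusters.

The barriers obtained here are barriers in measure: clusters may still be joined through an exponentially small set of solutions. The constant $\gamma$ is not explicit, and the critical density itself is not treated. Ensembles that violate (A1), such as random $k$-SAT, would require a further argument.

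## Appendix I: Proof of Lemma 2

It suffices to show that $\{Z>q^ne^{sn/2}\}$ is negligible. Let $\tilde Z\ge Z$ be the partition function with weights $\psi+\epsilon$, where $\epsilon$ is small enough that $\mathsf E\tilde Z\le q^ne^{sn/8}$. The function $\log\tilde Z$ has bounded differences in the constraints.

With probability bounded below, $Z\ge q^ne^{-o(n)}$ and $\tilde Z\le q^ne^{sn/4}$. By (2), there is an $o(1)$-balanced word $x$ with $\mathsf P_x(\tilde Z\le q^ne^{sn/4})\ge e^{-o(n)}$. Concentration gives

$$\mathsf E_x\log\tilde Z\le n\log q+sn/4+o(n).$$

This expectation depends only on the empirical distribution of $x$. Coupling the constraints shows that it varies by $O(\nu n)$ among $\nu$-balanced words. For small $\nu$, all such words therefore have $\mathsf P_x(\tilde Z>q^ne^{sn/2})\le e^{-\Omega(n)}$. Now apply (2). ∎

## Appendix II: Proof of Proposition 2

By (A4), a constraint message has a zero only if all its inputs are point masses. The probability $p_*$ that $Y$ is a point mass is therefore positive, and

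$$p_*=g(c_0p_*^{k-1}).$$

Here $g(t)$ is the probability that $\mathrm{Poisson}(t)$ constraints with known children exclude every wrong root value. It is strictly increasing and less than $1$.

Put $F(p)=g(c_1p^{k-1})$. Then $F(p)>p$ on some interval $[p_*,p_{**}]$. The iterates $F^L$ converge on this interval to a single fixed point above $p_{**}$. By the mean value theorem, there are $L$ and $p\in[p_*,p_{**}]$ with

$$F^L(p)-p(F^L)'(p)>p.\tag{7}$$

Consider the following deduction rule. At each variable, exclude the values forbidden by constraints whose children are all assigned. Assign a value if exactly one remains. If the leaves in generation $L$ are revealed independently with probability $p$, this rule determines the root with probability $F^L(p)$. By Russo's formula, the expected number of revealed leaves that are indispensable is $p(F^L)'(p)$.

Now let the decoder output a value only if the rule yields that value, and still yields it after any one leaf is erased. Apply this decoder in the ensemble softened by $\eta$, in which each constraint is inactive with probability $\eta$. Suppose the leaf estimates are conditionally independent, correct with probability at least $p$, and wrong with probability at most $\epsilon$.

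A wrong output requires two wrong leaves or an inactive constraint. Its probability is at most $C_L(\epsilon^2+\eta)$. A correct output has probability at least the left side of (7), minus $C_L(\epsilon+\eta)$.

For small $\epsilon<p$ and then small $\eta$, the output satisfies the same two bounds as the inputs. By induction they hold at every depth divisible by $L$, which implies reconstruction. ∎

## Appendix III: Proof of Theorem 4

Distances in this appendix count edges of $H$. Constants do not depend on $R$, $r$ or $n$.

Let $m,m'$ be the messages of two regular words, and let $h=m'-m$. Suppose $\|h\|\le r$, where $r$ is one of the scales in Definition 2. The *inputs* of a directed edge are the edges entering its tail, other than its own reversal. Our normalization gives

$$|h_e|\le\sqrt\theta\sum_{e'\text{ input of }e}|h_{e'}|+(\text{the two residuals at }e).\tag{8}$$

We first show that $h$ cannot be concentrated on few edges.

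**Lemma 6 (Delocalization).** *There are $\alpha,\beta>0$ such that, if $\omega\le\kappa\alpha/2$ and $r_0$ is small, then $\sum_e|h_e|^4\le Cr^{2+\beta}n$.*

*Proof:* Put $\ell=\lfloor\alpha\log(1/r)\rfloor$, with $\alpha$ small. Call a node *rough* if its neighborhood of radius $\ell+2$ contains a cycle, a node that is not $r$-tame for $m$, or a residual of $m$ or $m'$ above $r^3$. By regularity there are at most $r^5n$ rough nodes.

*Step 1: Choice of a level.* Fix $M\ge2$ such that $M\lambda$ exceeds every possible $|h_e|$. Let $N(z)=\#\{e:|h_e|\ge z\}$, and let $t\ge4$ be a large constant. Choose $z\in\{\lambda,\lambda/M,\lambda/M^2,\dots\}$ to maximize $z^tN(z)$. Then $N(Mz)\le M^{-t}N(z)$. We claim that

$$z^tN(z)\le Cr^{2+\kappa\alpha/2}n.\tag{9}$$

We always have $z^2N(z)\le r^2n$, so (9) holds if $z<\sqrt r$. Assume $z\ge\sqrt r$, and let $V$ be the set of tails of the edges counted by $N(z)$. Then $N(z)/\Delta\le|V|\le rn$, and we may assume $V\neq\emptyset$.

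*Step 2: Closure.* Start with $F=V$. Whenever a path of length between $2$ and $2\ell+4$ has its ends in $F$ and its interior outside $F$, add its interior to $F$. The two ends may coincide.

Each addition raises the number of spanned edges minus the number of nodes by at least one. After at most $2|V|$ additions, $|F|\le10\ell|V|\le\sqrt r\,n$. By the sparsity of $H$, every subset of $F$ then satisfies

$$\#\text{edges}-\#\text{nodes}\le20C_0\alpha|V|.\tag{10}$$

For small $\alpha$, the process must therefore stop before $2|V|$ additions. Regard $F$ as an induced subgraph. Its nodes outside $V$ have degree at least two in $F$.

*Step 3: Inputs from outside.* Let $e$ enter a non-rough node of $F$ from outside. The tree of its iterated inputs, to depth $\ell$, avoids $F$. These trees are disjoint for different $e$, since otherwise another path could be added. All differences in them are below $z\le\lambda$.

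Recompute the messages in such a tree from its inputs at depth $\ell$. This changes them by at most $C\Delta^\ell r^3\le r^2$. Now change the inputs at depth $\ell$ from $m$ to $m'$, one at a time in depth-first order. At each step, every side message is the recomputed version of either $m$ or $m'$, so it is within $2\lambda$ of $m$. Hence

$$|h_e|\le C\sum_{e'\text{ at depth }\ell}w(\pi_{e,e'})|h_{e'}|+2r^2,$$

where $\pi_{e,e'}$ joins the two tails.

Call $e$ a *source* if $|h_e|\ge\epsilon_0z$, for a small constant $\epsilon_0$. Tameness gives $S_\ell\le Cr^{\kappa\alpha/2}$. By Cauchy–Schwarz and disjointness, the number of sources is at most

$$Cr^{2+\kappa\alpha/2}n/z^2.\tag{11}$$

*Step 4: Counting $V$.* Call a node *exceptional* if it is rough, receives a source, or meets an edge with $|h_e|\ge Mz$. Let $X$ be the number of exceptional nodes. Fix $j$ with $2M\theta^{j/2}<1/2$.

We use the following observation. Let $T\subseteq F$ be an induced tree of diameter at most $6j$ that contains a node $v\in V$. Suppose at most two edges join $T$ to the rest of $F$, and they attach at distance at least $j$ from $v$. Then $T$ contains an exceptional node. Otherwise, expanding (8) from $v$ to the boundary of $T$ would give

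$$z\le2M\theta^{j/2}z+C_j(\epsilon_0z+r^3)<z,$$

for small $\epsilon_0$ and $r_0$.

Obtain $F'$ from $F$ by $j$ rounds of deleting all nodes of degree at most one. The deleted nodes form trees of diameter at most $2j$. Each of these is either a component of $F$, or hangs from $F'$ by one edge and has height at most $j$.

Let $s$ have degree at most one in $F'$. It has a neighbor deleted in round $j$, which has a neighbor deleted in round $j-1$, and so on. This leads to a leaf of $F$ at distance $j$, and that leaf belongs to $V$. The observation applies to $s$ together with its hanging trees. So at most $X$ nodes have degree at most one in $F'$. Summing $\deg-2$ over $F'$ and using (10), at most $2X+40C_0\alpha|V|$ nodes have degree at least three.

Now take any $v\in V$. If its component was deleted entirely, the observation applies to that component. Otherwise, let $s$ be the node of $F'$ nearest to $v$. If all nodes of $F'$ within distance $j$ of $s$ have degree two, they form a short cycle or a path. A short cycle is rough. To a path with its hanging trees, the observation applies again.

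Thus every $v\in V$ is within distance $3j$ of an exceptional node, or of a node whose degree in $F'$ is not two. It follows that

$$|V|\le C(X+\alpha|V|),$$

with $C$ independent of $\alpha$ and $t$. The edges with $|h_e|\ge Mz$ contribute at most $2\Delta M^{-t}|V|$ to $X$. Take $t$ large and $\alpha$ small, so that this term and $\alpha|V|$ can be absorbed. Then (11) and the bound on rough nodes prove (9).

Finally, for every level $z'$ in our grid, maximality and (9) give

$$\sum_e|h_e|^4\le z'^2r^2n+CN(z')\le z'^2r^2n+Cz'^{-t}r^{2+\kappa\alpha/2}n.$$

Choosing $z'$ of order $r^{\kappa\alpha/(2t+4)}$ proves the lemma with $\beta=\kappa\alpha/(t+2)$. ∎

**Lemma 7 (Halving the Radius).** *For suitable $\omega$ and $r_0$, the regular message vectors within distance $r$ of a regular $m$ can be covered by $e^{o(n)}$ balls of radius $r/2$ with regular centers.*

*Proof:* Let $\ell'=\lfloor\alpha'\log(1/r)\rfloor$, where $\alpha'\le\alpha$ is small compared with $\beta$. Set $\omega=\kappa\alpha'/4$. Let $J$ be the derivative of $\mathsf B^{\ell'}$ at $m$. Set to zero the rows whose tails are rough, where roughness now refers to $m$ alone. Then $J$ does not depend on $m'$.

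The first two derivatives of each BP update are bounded in logarithmic coordinates. Taylor's formula, the residual bound and Lemma 6 give

$$\|h-Jh\|\le C^{\ell'}(r^{1+\beta/2}+r^6)+Cr^{5/2}\le Cr^{1+\beta/4}.\tag{12}$$

The block of $J$ belonging to a path $\pi$ has norm at most $Cw(\pi)$, and it vanishes unless all nodes of $\pi$ are tame.

We bound such an operator on a finite tree by the decomposition used in Haagerup's inequality [19]. Root the tree, and split each path at its highest node $s$ into parts of lengths $i$ and $\ell'-i$. Let $\phi,\phi'\ge0$ be functions on the nodes, and let $\phi_{s,i}$ be the restriction of $\phi$ to the descendants of $s$ at distance $i$. By Cauchy–Schwarz, the bilinear form with kernel $w$ is at most

$$\sum_{i=0}^{\ell'}\ \sum_{s\text{ tame}}\sqrt{S_i(s)S_{\ell'-i}(s)}\;|\phi_{s,i}|_2\,|\phi'_{s,\ell'-i}|_2\le C(\ell'+1)r^\omega|\phi|_2|\phi'|_2.$$

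So the restriction of $J$ to any tree has Euclidean operator norm at most $\varrho=C(\ell'+1)r^\omega$.

For fixed $p$, all but $o(n)$ diagonal entries of $(JJ^{\mathsf T})^p$ are computed inside a tree, and the remaining ones are bounded. Thus

$$\operatorname{tr}(JJ^{\mathsf T})^p\le Cn\varrho^{2p}+o(n).$$

At most $C4^{-p}n+o(n)$ singular values of $J$ exceed $2\varrho$. Since $p$ is arbitrary, their number is $o(n)$.

By (12), every admissible $h$ lies within $C(\varrho+r^{\beta/4})r$ of the span of the corresponding left singular vectors. For small $r_0$ this distance is at most $r/10$. A ball of radius $2r$ in that span has an $r/10$-net of size $e^{o(n)}$. Choose one regular vector from each nonempty cell of the resulting cover. ∎

*Proof of Theorem 4:* By Lemma 3 and a finite net of matrices $T$, the regular words in a $d$-ball of radius $\delta_0$ fall into a bounded number of groups. In each group, the beliefs have diameter at most $C\delta_0$.

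At a constraint, the marginals of the distribution proportional to $\psi^\eta\prod_vm_{v\to a}$ determine the incoming messages. Indeed, two such distributions with equal marginals have zero symmetrized relative entropy. By compactness, this inverse map is uniformly continuous. The marginals equal the beliefs $b_v$ up to the residual. Hence, for small $\delta_0$ and $r_1$, the message vectors in each group have diameter at most $r_0$.

Apply Lemma 7 at the finitely many scales from $r_0$ down to $r_1$. Each group is then covered by $e^{o(n)}$ message balls of radius $r_1$. Beliefs are Lipschitz functions of messages, with a constant independent of $R$. If $r_1$ is small compared with $\zeta$, each ball accounts for at most one point of a $\zeta$-separated set. Finally, choose $R$ large enough that the irregular words are negligible. ∎
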